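\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Hedging the Seller's Plan]{Hedging the Seller's Plan:\\ Dynamic item prices beat one half in combinatorial markets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a seller who knows the valuations of all buyers and posts anonymous item prices, which may be revised between arrivals. Buyers arrive in an adversarial order and break ties adversarially. For submodular and, more generally, XOS valuations, the best known guarantee has been one half of the optimal welfare, which is already attainable when only a prior over valuations is known. We show that one half is not the right answer: in every XOS market, dynamic item prices guarantee a fraction $1/2+10^{-7}$ of the optimum. We then show that one half can also be beaten by an absolute constant when the benchmark is the configuration linear program. This gives a randomized polynomial-time pricing scheme, using demand and XOS queries, with a guarantee strictly above one half.
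\end{abstract}

\maketitle

\section{Introduction}

In this paper, we ask whether a seller who knows the buyers' valuations can use posted prices to secure more than half of the optimal welfare. We show that he can in every market with XOS valuations, and hence in every market with monotone submodular valuations, provided that prices may be revised between arrivals.

The seller faces two constraints. The first is \textit{anonymity}: prices are posted before he learns who comes next. The second is \textit{free choice}: the arriving buyer takes any bundle that maximizes her utility, and the purchase is final. She may therefore take items that were intended for others and leave behind items that nobody else wants.

The standard remedy is to choose an allocation and price each item at half of its contribution to it. This guarantees half of the allocation's welfare \citep{fgl}. When valuations are random, one half cannot be improved, even with a single item and dynamic prices. The example behind that bound relies on the seller's uncertainty, which raises the question of whether full information allows more \citep{ceff,eff}. The question was first asked for static prices. To our knowledge, it has remained open for submodular valuations even with dynamic prices.

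We settle the dynamic case. For every XOS market and every allocation, there is a dynamic pricing scheme that guarantees a fraction $1/2+10^{-7}$ of the welfare of that allocation (Theorem~\ref{thm:main}). The constant is small, and we have not optimized it. It does not depend on the number of buyers, the number of items, or the range of the values.

The scheme starts from prices slightly above one half. These prices are justified when a buyer purchases enough of her intended bundle, or enough items whose prices include a reserve. Before each arrival, the seller checks whether some buyer would do neither. If so, he \textit{hedges} that buyer, by moving part of her plan to the bundle she actually demands. The main step of the proof is that a bundle which threatens the guarantee also makes the hedge pay for itself (Propositions~\ref{prop:sale} and~\ref{prop:hedge}).

Finally, we turn to computation. Theorem~\ref{thm:main} beats one half of the optimum only when it starts from a nearly optimal allocation, which is hard to find. We remove this requirement by showing that one half can be beaten, by a smaller absolute constant, relative to the best \textit{fractional} allocation (Theorem~\ref{thm:lp}). The resulting scheme runs in polynomial time.

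\subsection{Related Literature}

The closest result is that of \citet{fgl}, who show that static item prices obtain half of the expected optimal welfare for independent XOS valuations. \citet{dfkl} place this result in a general framework and obtain the same ratio efficiently from the configuration linear program. Our accounting builds on theirs: sold items are paid for by revenue, and unsold items by the buyers' utility. Better ratios are known when buyers arrive in random order \citep{ehks} or when items have many copies \citep{cdhw}. We make neither assumption.

The full-information model with dynamic prices is due to \citet{ceff}. They obtain the full optimum for unit-demand buyers, and show that this is impossible for coverage valuations. Later papers obtain the full optimum for other subclasses of gross substitutes \citep{bef,bkk,bbs,px}. For static prices, \citet{eff} obtain $1/2+1/86$ when buyers are unit-demand with binary values. \citet{efrs} study identical items, where for submodular buyers they obtain $2/3$ with static prices and the full optimum with dynamic prices. None of these guarantees covers general submodular or XOS valuations.

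Our treatment of fractional allocations uses three familiar ideas. The first is to price each item by its own continuation value, computed from a fractional solution, as in \citet{ahl}. The second is the randomized rounding of \citet{dns} for XOS valuations. The third is to beat a natural ratio by applying different procedures to fractional solutions of different shapes, as \citet{fv} do for offline submodular welfare maximization.

Section~\ref{sec:background} describes the market and the obstacle at one half. Section~\ref{sec:framework} introduces the seller's bookkeeping and the pricing procedure, and Section~\ref{sec:analysis} proves its guarantee. Section~\ref{sec:lp} treats fractional allocations and computation. Section~\ref{sec:discussion} discusses the limits of the results.

\section{Selling to sequential buyers: The one-half barrier}\label{sec:background}

\subsection{Markets and pricing schemes}

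There is a set $N$ of $n$ \textbf{buyers} and a set $M=\{1,\ldots,m\}$ of indivisible \textbf{items}. For a vector $a$ and a set of items $S$, write $a(S)=\sum_{j\in S}a_j$. For a real number $z$, write $z^+=\max\{z,0\}$.

Each buyer $i$ has an \textbf{XOS} valuation: there is a finite nonempty set $\mathcal A_i\subseteq\mathbb R_+^M$ of \textbf{clauses} such that
\[
v_i(S)=\max_{a\in\mathcal A_i}a(S)\qquad\text{for all }S\subseteq M.
\]
A clause attaining the maximum \textbf{supports} $S$. Every monotone submodular valuation with $v_i(\emptyset)=0$ is XOS \citep{lln}. An \textbf{allocation} is a list $(O_i)_{i\in N}$ of disjoint bundles, and its \textbf{welfare} is $\sum_i v_i(O_i)$.

A \textbf{dynamic pricing scheme} posts, before each arrival, prices $p\in\mathbb R_+^R$ on the set $R$ of unsold items. These prices may depend on all valuations and on past arrivals and purchases. Then some buyer $i$ who has not yet arrived buys a \textbf{demanded} bundle, that is, a maximizer of $v_i(S)-p(S)$ over $S\subseteq R$, and leaves.

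\begin{defn}
A scheme \textbf{guarantees} $G$ if the final allocation has welfare at least $G$ for every order of arrival and every choice of demanded bundles.
\end{defn}

In particular, the next buyer and her bundle may be chosen after the current prices are seen. We need only the following property of demand.

\begin{lem}\label{lem:demand}
Let $S$ be demanded by $i$ at prices $p$, let $b\in\mathcal A_i$ support $S$, and let $U=v_i(S)-p(S)$. Then $b_j\ge p_j$ for all $j\in S$, and
\begin{equation}\label{eq:demand}
\sum_{j\in R}(a_j-p_j)^+\le U\qquad\text{for all }a\in\mathcal A_i.
\end{equation}
\end{lem}

\begin{proof}
If $b_j<p_j$ for some $j\in S$, then $S\setminus\{j\}$ gives utility at least $U-(b_j-p_j)>U$, a contradiction. The bundle $\{j\in R:a_j>p_j\}$ gives utility at least the left side of \eqref{eq:demand}.
\end{proof}

\subsection{The obstacle}

Pricing every item at a common fraction of its contribution cannot beat one half. This remains true if the prices are recomputed after every purchase.

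\begin{example}\label{ex:two}
There are two buyers and two items. Buyer 1 has value $1$ for every nonempty bundle. Buyer 2 has value $1$ for bundles containing item 2, and value $0$ otherwise. The optimum gives item $i$ to buyer $i$, so both items contribute $1$ and receive the same price. If that price exceeds $1$, nothing is sold at it. Otherwise, buyer 1 may arrive first and take item 2. In both cases, sending buyer 1 first holds welfare to at most $1$, whatever prices follow.
\end{example}

The seller must therefore react to a deviation before it happens. The next section describes a way of doing so in any XOS market.

\section{Claims and hedges: A framework for pricing}\label{sec:framework}

Throughout, let
\[
\eps=10^{-7},\qquad c=\tfrac12+\eps,\qquad \lambda=\tfrac1{100},\qquad \kappa=\frac{c}{1-c}-1=\frac{4\eps}{1-2\eps}<5\eps .
\]

\subsection{Model of the seller's plan}

The seller's plan consists of claims. They are used only to compute prices and give buyers no rights.

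A \textbf{claim} of a buyer on an item is a pair $(y,w)$, consisting of a \textbf{share} $y\in[0,c]$ and a \textbf{weight} $w\ge0$. Each unsold item carries at most two claims, held by different buyers. Denote them by $(y_1,w_1)$ and $(y_2,w_2)$, writing $(0,0)$ for a missing claim, and let
\[
q=\max\{y_1w_1,\ y_2w_2\},\qquad g=y_1w_1+y_2w_2-y_1y_2\max\{w_1,w_2\}.
\]
The item's \textbf{price} $p$ and \textbf{book value} $F$ are
\begin{equation}\label{eq:book}
p=\max\{q,g\},\qquad F=\lambda q+(1-\lambda)p .
\end{equation}
Thus $q\le F\le p$. An item with a single claim $(y,w)$ has $q=F=p=yw$, and reducing a share to zero has the same effect as deleting the claim. We add a subscript $j$ when the item needs to be named.

To interpret these formulas, suppose that a fraction $x$ of a buyer's utility is used to pay for the items of one clause. An item of weight $w$ can then sustain the price that solves $p=x(w-p)$. This price is $yw$, where $x=y/(1-y)$. The usual half prices correspond to $x=1$, and the share $c$ overspends by $\kappa$. The difference $p-F$ is a reserve that will help cover this overspending.

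Fix an allocation $(O_i)_{i\in N}$ and, for each buyer $i$, a clause $a^i$ supporting $O_i$.

\begin{defn}
A \textbf{ledger} is a collection of claims as above, held by the remaining buyers, in which each remaining buyer $i$ has one of two statuses.
\begin{enumerate}
\item She is \textbf{committed}: each claim she holds on an item $j$ equals $(c,a^i_j)$.
\item She is \textbf{hedged}: there are a clause $b^i\in\mathcal A_i$ and a pair
\[
(r,s)\in\left\{\left(\tfrac37,\tfrac15\right),\ \left(\tfrac{59}{119},\tfrac1{61}\right)\right\}
\]
such that each claim she holds on an item $j$ equals $(r,a^i_j)$ or $(s,b^i_j)$.
\end{enumerate}
The \textbf{value} of the ledger is $\Phi=\sum_{j\in R}F_j$.
\end{defn}

Hedged buyers do not overspend. Since $\frac34+\frac14=\frac{59}{60}+\frac1{60}=1$, both pairs satisfy
\begin{equation}\label{eq:budget}
\frac r{1-r}+\frac s{1-s}=1 .
\end{equation}

\subsection{The hedging procedure}

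Let $i$ be a committed buyer. Let $S$ be a bundle that she demands at the ledger's prices, with supporting clause $b$ and utility $U=v_i(S)-p(S)$.

To \textbf{clear} $S$ for $i$ is to do the following on each item $j\in S$. If $i$ holds a claim on $j$, delete it. Otherwise, if $j$ carries two claims, delete one with the smaller product $yw$. Afterwards, $j$ carries at most one claim, which is not held by $i$, and its book value $F^0_j$ satisfies
\begin{equation}\label{eq:cleared}
F_j^0\le q_j\le F_j\le p_j .
\end{equation}
If $i$ held no claim on $j$, then $F_j^0=q_j$. The \textbf{clearing cost} is $C=\sum_{j\in S}C_j$, where $C_j=F_j-F_j^0\ge0$.

\begin{defn}
The pair $(i,S)$ is \textbf{unsafe} if $C<U/20000$.
\end{defn}

To \textbf{hedge} an unsafe pair, first compute, at the current prices,
\[
K=\sum_{j\in S}\min\{b_j-p_j,\ p_j\},\qquad
(r,s)=\begin{cases}
\left(\frac37,\frac15\right)&\text{if }K\le U/15,\\[3pt]
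\left(\frac{59}{119},\frac1{61}\right)&\text{if }K>U/15 .
\end{cases}
\]
Then clear $S$ for $i$, give $i$ the claim $(s,b_j)$ on each $j\in S$, and reduce her shares on items outside $S$ from $c$ to $r$. The result is a ledger in which $i$ is hedged, with $b^i=b$, and all other statuses are unchanged.

The \textbf{hedging procedure} starts with every buyer $i$ committed and holding the claim $(c,a_j^i)$ on each $j\in O_i$. It repeats the following steps until no buyer remains.
\begin{enumerate}
\item While the current ledger has an unsafe pair, hedge one such pair.
\item Post the prices \eqref{eq:book}.
\item When a buyer $i$ arrives and buys $S$, remove the items of $S$ with their claims, and delete all other claims of $i$.
\end{enumerate}
A buyer is hedged at most once, so there are at most $n$ hedges in total.

In Example~\ref{ex:two}, both prices start at $c$. The pair $(1,\{2\})$ has $C=0$ and $K=U>0$, so it is unsafe. Hedging it lowers the price of item 1 to $59/119$ and raises the price of item 2 to $c+(1-c)/61$. The outcome is then optimal in either order of arrival.

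\section{Analysis of the hedging procedure}\label{sec:analysis}

\subsection{Main Result}

We first state the guarantee and derive it from two properties of the ledger, which are proved in the next subsection.

\begin{thm}\label{thm:main}
In every market with XOS valuations, the hedging procedure started from an allocation of welfare $W$ guarantees $(\frac12+10^{-7})W$. In particular, dynamic item prices guarantee a fraction $\frac12+10^{-7}$ of the optimal welfare.
\end{thm}

\begin{proof}
Initially, $\Phi=\sum_i c\,a^i(O_i)=cW$. At the end no claim remains, so $\Phi=0$. By Proposition~\ref{prop:hedge}, hedging never decreases $\Phi$. Prices are posted only when there is no unsafe pair, so by Proposition~\ref{prop:sale} the purchase of $S$ by $i$ decreases $\Phi$ by at most $v_i(S)$. The values of the purchased bundles therefore sum to at least $cW$.
\end{proof}

\subsection{The effects of sales and hedges}

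We begin with two lemmas about a single item. The first bounds the loss from reducing a share, and the second bounds the gain from adding a claim.

\begin{lem}\label{lem:reduce}
Consider an item with claims $(y_1,w_1)$ and $(y_2,w_2)$ and price $p$, and let $e=(w_1-p)^+$.
\begin{enumerate}
\item[(a)] Deleting the first claim decreases the book value by at most $\dfrac{y_1}{1-y_1}\,e$.
\item[(b)] Reducing $y_1$ by $d\in[0,y_1]$ decreases the book value by at most $1.011\,\dfrac{d}{1-y_1}\,e$.
\end{enumerate}
\end{lem}

\begin{proof}
Let primes denote quantities after $y_1$ is reduced by $d$. Put $w=\max\{w_1,w_2\}$ and $\sigma=w_1-y_2w$. Then $g'=g-d\sigma$, and
\begin{equation}\label{eq:sigma}
w_1-g=(1-y_1)\sigma+y_2(w-w_2)\ge(1-y_1)\sigma .
\end{equation}
We claim that
\begin{equation}\label{eq:pdrop}
p-p'\le\frac{d\,e}{1-y_1}.
\end{equation}
There are three cases. If $p=y_2w_2$, then $p'\ge p$. If $p=y_1w_1$, then $p-p'\le dw_1$ and $e=(1-y_1)w_1$. If $p=g$, then $p-p'\le d\sigma$, and \eqref{eq:sigma} applies. This proves \eqref{eq:pdrop}.

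For (a), take $d=y_1$. Then $F'=p'$ and $F\le p$, so \eqref{eq:pdrop} gives the bound.

For (b), we also show that
\begin{equation}\label{eq:qdrop}
q-q'\le\frac{d\,e}{(1-c)(1-y_1)} .
\end{equation}
If $y_1w_1\le y_2w_2$, then $q'=q$. Otherwise, $q=y_1w_1$ and $q-q'\le dw_1$. In this case $y_2w=\max\{y_2w_1,y_2w_2\}\le cw_1$, so $\sigma\ge(1-c)w_1$. By \eqref{eq:sigma}, $w_1-g\ge(1-y_1)(1-c)w_1$, and the same lower bound holds for $w_1-q=(1-y_1)w_1$. Hence $e\ge(1-y_1)(1-c)w_1$, which proves \eqref{eq:qdrop}. Combining \eqref{eq:pdrop} and \eqref{eq:qdrop} gives (b), because $1-\lambda+\lambda/(1-c)<1.011$.
\end{proof}

\begin{lem}\label{lem:add}
Consider an item with at most one claim and book value $F^0$. Let $F^0\le\pi\le w$, and put $z=w-\pi$ and $k=\min\{z,\pi\}$. Adding a claim $(s,w)$ with $s\le\frac12$ increases the book value by at least
\[
\max\big\{(1-\lambda)(1-c)\,s\,(z+k),\ \ sz-(1-s)k\big\}.
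\]
\end{lem}

\begin{proof}
Let the existing claim be $(y,u)$, so that $F^0=yu$. Let $q$, $g$ and $F$ refer to the item after the addition. Then
\[
g-F^0=s\big(w-y\max\{w,u\}\big)=s\min\{(1-y)w,\ w-F^0\}.
\]
We have $(1-y)w\ge(1-c)(z+k)$, and also $w-F^0\ge z\ge(z+k)/2\ge(1-c)(z+k)$. Since $q\ge F^0$, it follows that
\[
F-F^0\ge(1-\lambda)(g-F^0)\ge(1-\lambda)(1-c)\,s\,(z+k).
\]
For the second bound, $F\ge q=\max\{F^0,sw\}$ gives $F-F^0\ge\max\{0,\ sz-(1-s)\pi\}$. If $k=\pi$, this is the desired bound. If $k=z$, then $sz-(1-s)k\le0$, and the bound holds as well.
\end{proof}

We can now show that each sale pays for the value it removes from the ledger.

\begin{prop}\label{prop:sale}
Suppose that the ledger has no unsafe pair and that buyer $i$ buys a demanded bundle $S$. Then $\Phi$ decreases by at most $v_i(S)$.
\end{prop}

\begin{proof}
Let $U=v_i(S)-p(S)$. The decrease consists of $\sum_{j\in S}F_j$ and the losses from deleting the claims of $i$ outside $S$.

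\smallskip\noindent\textbf{Case 1. Buyer $i$ is hedged.}
The first part is at most $p(S)$. By Lemma~\ref{lem:reduce}(a), the second part is at most
\[
\frac r{1-r}\sum_{j\in R}(a^i_j-p_j)^++\frac s{1-s}\sum_{j\in R}(b^i_j-p_j)^+ .
\]
By \eqref{eq:demand} and \eqref{eq:budget}, this is at most $U$.

\smallskip\noindent\textbf{Case 2. Buyer $i$ is committed.}
Let $D$ be the set of items on which she holds claims, and let $e_j=(a^i_j-p_j)^+$. Let $C_j$ be the clearing costs of the pair $(i,S)$. We bound the loss on each item.
\begin{itemize}
\item If $j\in D\setminus S$, the loss is at most $(1+\kappa)e_j$, by Lemma~\ref{lem:reduce}(a).
\item If $j\in S\cap D$, the same lemma gives $0\le C_j\le(1+\kappa)e_j$. Hence the loss is $F_j\le p_j+(1+\kappa)e_j-\lambda C_j$.
\item If $j\in S\setminus D$, then $C_j=F_j-q_j\le p_j-q_j$. Hence the loss is $F_j=p_j-\lambda(p_j-q_j)\le p_j-\lambda C_j$.
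\end{itemize}
Summing and using \eqref{eq:demand}, the decrease is at most $p(S)+(1+\kappa)U-\lambda C$. The pair $(i,S)$ is not unsafe, so $\lambda C\ge 5\eps U\ge\kappa U$. The decrease is therefore at most $p(S)+U=v_i(S)$.
\end{proof}

It remains to show that unsafe pairs can be removed at no cost. This is where the two kinds of hedge are needed. When $K$ is small, the buyer's utility comes mostly from items that she values far above their prices, and a large share on these items is profitable. When $K$ is large, a small share is profitable, because of the term $k$ in the first bound of Lemma~\ref{lem:add}.

\begin{prop}\label{prop:hedge}
Hedging an unsafe pair does not decrease $\Phi$.
\end{prop}

\begin{proof}
Let $(i,S)$ be unsafe. All prices below are those before the hedge. We consider the three operations in turn.

Clearing $S$ decreases $\Phi$ by $C<0.00005\,U$.

Reducing the shares of $i$ affects only items outside $S$. By Lemma~\ref{lem:reduce}(b) and \eqref{eq:demand}, it decreases $\Phi$ by at most
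\[
L=1.011\,\frac{c-r}{1-c}\,U .
\]

For the new claims, apply Lemma~\ref{lem:add} to each cleared item $j\in S$, with $\pi=p_j$ and $w=b_j$. Its hypothesis $F^0_j\le p_j\le b_j$ holds by \eqref{eq:cleared} and Lemma~\ref{lem:demand}. The quantities $z$ sum to $U$, and the quantities $k$ sum to $K$. The new claims therefore increase $\Phi$ by at least
\[
G=\max\big\{(1-\lambda)(1-c)\,s\,(U+K),\ \ sU-(1-s)K\big\}.
\]

\smallskip\noindent\textbf{Case 1. $K\le U/15$.}
Here $(r,s)=(\frac37,\frac15)$ and $\frac{c-r}{1-c}<0.143$. Thus
\[
L\le0.1446\,U,\qquad G\ge\left(\frac15-\frac45\cdot\frac1{15}\right)U\ge0.1466\,U .
\]

\noindent\textbf{Case 2. $K>U/15$.}
Here $(r,s)=(\frac{59}{119},\frac1{61})$ and $\frac{c-r}{1-c}<0.00841$. Thus
\[
L\le0.00851\,U,\qquad G\ge\frac{99}{100}\left(\frac12-\eps\right)\frac1{61}\cdot\frac{16}{15}\,U\ge0.00865\,U .
\]
In both cases, $G-L-C\ge0$.
\end{proof}

\section{Pricing from a fractional allocation}\label{sec:lp}

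We now replace the starting allocation by one that can be computed efficiently. The \textbf{configuration linear program} maximizes $\sum_{i,S}x_{i,S}\,v_i(S)$ over $x\ge0$, subject to
\[
\sum_{S\subseteq M}x_{i,S}=1\quad(i\in N),\qquad \sum_{i\in N}\sum_{S\ni j}x_{i,S}\le1\quad(j\in M).
\]
Its value $V$ is at least the optimal welfare. We assume $V>0$, since otherwise there is nothing to prove.

A \textbf{demand query} returns some demanded bundle at given prices, and an \textbf{XOS query} returns a clause supporting a given bundle. An optimal solution of the program, with polynomially many nonzero entries, can be found in polynomial time with demand queries \citep{bn}.

\begin{thm}\label{thm:lp}
In every market with XOS valuations, some dynamic pricing scheme guarantees $(\frac12+10^{-45})V$.

If the clauses have integer entries, there is also a randomized scheme whose guarantee has expectation at least $(\frac12+10^{-45})V$. It uses demand and XOS queries, and runs in time polynomial in $n$, $m$ and the bit length of the entries. All its random choices are made before the first arrival and may be public.
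\end{thm}

The proof chooses among three schemes, according to the shape of an optimal solution $x$. For each buyer $i$, independently, draw a bundle $S$ with probability $x_{i,S}$. Let $X_i\in\mathbb R_+^M$ agree on $S$ with a fixed clause supporting $S$, and be zero elsewhere. Put $\mu_j=\sum_i\E X_{ij}$. Then
\begin{equation}\label{eq:load}
\sum_j\mu_j=V,\qquad \sum_i\Pr[X_{ij}>0]\le1\quad\text{for every }j .
\end{equation}
Let $t=10^{-18}$ and $\theta=t^2$. Call $X_{ij}$ \textbf{high} if $X_{ij}>(\frac12+\theta)\mu_j$, and define
\[
h_{ij}=\Pr[X_{ij}\text{ is high}],\qquad H_j=\sum_ih_{ij}\le1,\qquad Q_j=\sum_{i<k}h_{ij}h_{kj}\le\tfrac12 .
\]
When working with one item, we drop the index $j$ and rescale so that $\mu_j=1$. Items with $\mu_j=0$ contribute nothing to the bounds below, and we give them price zero in Propositions~\ref{prop:pairs} and~\ref{prop:sample}.

The first scheme rounds $x$ and applies the hedging procedure. It is useful when most items have a single buyer who is almost surely high.

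\begin{prop}\label{prop:round}
Give each item $j$ to a buyer with the largest $X_{ij}$. The expected welfare of this allocation is at least $\sum_j\mu_j(H_j^2-2Q_j)$.
\end{prop}

\begin{proof}
Each $X_i$ is bounded above by a clause of $i$, so the welfare is at least $\sum_j\max_iX_{ij}$. Fix an item, and let $i^*$ maximize $h_i$. Let $B_i$ be the event that $X_k=0$ for all $k\notin\{i,i^*\}$. This event is independent of $X_i$, and by \eqref{eq:load} it has probability at least $h_{i^*}$.

At most one of the terms $X_i\mathbf 1_{B_i}$ is positive. Indeed, if $X_i>0$ and $i\ne i^*$, then $B_k$ fails for every $k\neq i$. Therefore
\[
\E\max_iX_i\ \ge\ \sum_i\E[X_i]\Pr[B_i]\ \ge\ h_{i^*}\ \ge\ \sum_ih_i^2\ =\ H^2-2Q. \qedhere
\]
\end{proof}

The other two schemes price each item as a function of the set of remaining buyers. They rely on the following standard accounting.

\begin{lem}\label{lem:lottery}
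For each buyer $i$, let $Y_i$ be a random nonnegative vector, every realization of which is bounded above by a clause of $i$. For each item $j$, let $p_j:2^N\to\mathbb R_+$ satisfy $p_j(\emptyset)=0$ and
\begin{equation}\label{eq:step}
p_j(A)-p_j(A\setminus\{i\})\le\E\big(Y_{ij}-p_j(A)\big)^+\qquad\text{for all }i\in A\subseteq N .
\end{equation}
Posting $p_j(A)$ whenever $A$ is the set of remaining buyers guarantees $\sum_jp_j(N)$.
\end{lem}

\begin{proof}
Suppose that $i$ buys $S$ with utility $U$. By \eqref{eq:step} and \eqref{eq:demand}, the prices of the items left unsold fall by at most $U$ in total. So $\sum_{j\in R}p_j(A)$ decreases by at most $p(S)+U=v_i(S)$. This sum starts at $\sum_jp_j(N)$ and ends at zero.
\end{proof}

When several buyers may be high on an item, the departure of one lowers its price and raises the utility available to the others.

\begin{prop}\label{prop:pairs}
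Some dynamic pricing scheme guarantees $\sum_j\mu_j\left(\frac12+\theta Q_j/8\right)$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{lem:lottery} with $Y_i=X_i$. Fix an item. Put $\gamma=\theta/4$ and $\pi=\frac12+\gamma Q/2$, so that $\pi\le\frac12+\theta/16$. By \eqref{eq:load}, the number $T=\sum_i\E(X_i-\pi)^+$ lies in $[1-\pi,1]$. Define
\[
\alpha_i=\frac{1-\pi}{T}\,\E(X_i-\pi)^+ .
\]
Then $\sum_i\alpha_i=1-\pi$, and
\[
\E(X_i-\pi)^+\ \ge\ \alpha_i\ \ge\ (1-\pi)\,\tfrac{15}{16}\,\theta h_i\ \ge\ \gamma h_i .
\]
Let
\[
p(A)=\sum_{i\in A}\alpha_i+\gamma\sum_{i<k,\ \{i,k\}\cap A\ne\emptyset}h_ih_k .
\]
We have $p(\emptyset)=0$ and $p(N)=1-\pi+\gamma Q=\pi=\frac12+\theta Q/8$.

To check \eqref{eq:step}, fix $i\in A$ and put $\bar h=\sum_{k\notin A}h_k$. Then $p(A)\le\pi-\sum_{k\notin A}\alpha_k\le\pi-\gamma\bar h$. Since high values exceed $\pi$,
\[
\E\big(X_i-p(A)\big)^+\ \ge\ \E(X_i-\pi)^++\gamma h_i\bar h\ \ge\ \alpha_i+\gamma h_i\bar h\ =\ p(A)-p(A\setminus\{i\}). \qedhere
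\]
\end{proof}

When high values are often absent, the seller gains by tilting each buyer's lottery toward one sampled bundle.

\begin{prop}\label{prop:sample}
There is a scheme, determined by one sample of $(X_i)_{i\in N}$, whose guarantee has expectation at least $\sum_j\mu_j\left(\frac12+t(1-H_j)^2/8-4t^2\right)$.
\end{prop}

\begin{proof}
Let $(\hat X_i)_{i\in N}$ be the sample. Given the sample, let $Y_i$ equal $\hat X_i$ with probability $t$, and be distributed as $X_i$ otherwise. Fix an item, and let $\pi\ge0$ be the unique solution of
\begin{equation}\label{eq:fixed}
\pi=(1-t)\sum_i\E(X_i-\pi)^++t\sum_i(\hat X_i-\pi)^+ ,
\end{equation}
where the sample is held fixed. The function $p(A)=\sum_{i\in A}\E(Y_i-\pi)^+$ has $p(N)=\pi$, and it satisfies \eqref{eq:step} because $p(A)\le\pi$. By Lemma~\ref{lem:lottery}, it suffices to bound the expectation of $\delta=\pi-\frac12$ over the sample.

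Let $J$ be the number of buyers for whom $\hat X_i$ is high, and let $Z\ge0$ be the sum of $\hat X_i-\frac12$ over these buyers. By \eqref{eq:load}, the values that are positive but not high have total probability at most $1-H$. Hence $\bar Z=\E Z$ satisfies
\[
1\ \ge\ \bar Z\ \ge\ 1-\left(\tfrac12+\theta\right)(1-H)-\tfrac H2\ \ge\ \tfrac12-\theta .
\]
Independence across buyers gives $\E[ZJ]\le\bar Z(1+H)\le2$.

The second sum in \eqref{eq:fixed} is at least $Z-J\delta$. The first sum is at least $1-\pi$, by \eqref{eq:load}. It is also at least $\bar Z-H\delta$, as is seen by keeping only high values. Substituting each of these two bounds gives
\[
\delta\,(2-t+tJ)\ge t\left(Z-\tfrac12\right),\qquad
\delta\,\big(1+(1-t)H+tJ\big)\ge t\left(Z-\tfrac12\right)-\theta .
\]
Use the first inequality when $Z<\frac12$ and the second when $Z\ge\frac12$. Since $1/(1+H+tJ)\ge1/(1+H)-tJ$, we obtain for every sample
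\begin{equation}\label{eq:delta}
\delta\ \ge\ \frac{t\,(Z-\frac12)^+}{1+H}-\frac{t\,(\frac12-Z)^+}{2-t}-t^2ZJ-\theta .
\end{equation}

Let $\beta=\E(\frac12-Z)^+$. Since $\Pr[J=0]\ge1-H$, we have $(1-H)/2\le\beta\le\frac12$. Moreover, $\E(Z-\frac12)^+=\beta+\bar Z-\frac12\ge\beta-\theta$. Finally,
\[
\frac1{1+H}\ge\frac12+\frac{1-H}4,\qquad \frac1{2-t}\le\frac12+\frac t2 .
\]
Taking expectations in \eqref{eq:delta} and recalling that $\theta=t^2$,
\[
\E\delta\ \ge\ \frac{t\beta(1-H)}4-\frac{t^2}4-t\theta-2t^2-\theta\ \ge\ \frac{t(1-H)^2}8-4t^2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Let $\bar H=\sum_j\mu_jH_j/V$ and $\bar Q=\sum_j\mu_jQ_j/V$. At least one of the following cases holds.

\smallskip\noindent\textbf{Case 1. $\bar Q\ge\eps/4$.}
Proposition~\ref{prop:pairs} guarantees $(\frac12+\theta\eps/32)V$, and $\theta\eps/32>10^{-45}$.

\smallskip\noindent\textbf{Case 2. $1-\bar H\ge\eps/4$.}
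By Proposition~\ref{prop:sample} and Jensen's inequality, the expected guarantee is at least $(\frac12+t\eps^2/128-4t^2)V$, and $t\eps^2/128-4t^2>10^{-35}$.

\smallskip\noindent\textbf{Case 3. $\bar Q<\eps/4$ and $1-\bar H<\eps/4$.}
Since $H_j^2\ge1-2(1-H_j)$, the allocation in Proposition~\ref{prop:round} has expected welfare at least $(1-\eps)V$. By Theorem~\ref{thm:main}, the hedging procedure started from it has expected guarantee at least $(\frac12+\eps)(1-\eps)V\ge(\frac12+\eps/3)V$.

\smallskip
In Cases 2 and 3, some sample has a guarantee at least as large as the expectation. This proves the first statement.

\smallskip\noindent\textbf{Computation.}
The numbers $\bar H$ and $\bar Q$, the prices in Cases 1 and 2, and the allocation in Case 3 can all be computed in polynomial time from $x$ and its supporting clauses. Note that \eqref{eq:fixed} is a piecewise linear equation in one variable.

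The only remaining issue is that the hedging procedure examines every demanded bundle, while a query returns just one. We make demand unique. Let $\eta=1/(10^9nm)$, and replace each posted price $p_j$ by
\[
\tilde p_j=\eta\lceil p_j/\eta\rceil+\eta\,2^{-j}\ \in\ [p_j,\ p_j+2\eta].
\]
All values are integer multiples of $\eta$, and the sums $\sum_{j\in S}2^{-j}$ are distinct numbers in $[0,1)$. Different bundles therefore have different utilities at $\tilde p$.

Run the hedging procedure using the bundles demanded at $\tilde p$, while computing $U$, $C$ and $K$ from the ledger's prices $p$ as before. Lemma~\ref{lem:demand}, applied at $\tilde p$, shows that $b_j\ge p_j$ on such a bundle, and that \eqref{eq:demand} holds with $U+2m\eta$ on the right. The proofs of Propositions~\ref{prop:sale} and~\ref{prop:hedge} each use \eqref{eq:demand} with a total coefficient below $2$. Each sale or hedge thus incurs an additional loss of at most $4m\eta$.

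There are at most $2n$ sales and hedges, and $V\ge1$ by integrality. The total additional loss is at most $8nm\eta\le0.08\,\eps V$, which the margin $\eps V/3$ of Case 3 absorbs. Each of the at most $2n$ searches for an unsafe pair needs at most $n$ queries of each kind.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that one half is not the limit of dynamic item pricing in submodular or XOS markets with known valuations. The improvement holds against adaptive arrivals and arbitrary tie-breaking, and a version of it is attainable in polynomial time. Full information enters at one specific point. The seller can find the bundle that a buyer would deviate to, and can plan on that bundle before she arrives.

Our results do not identify the optimal ratio, and our constants should not be read as estimates of it. The ledger is cautious in two ways. It keeps at most two claims on each item, and it never counts an item for more than its price. Relaxing the second restriction seems the more promising route to a substantially larger guarantee. It would require using the absence of buyers willing to take an item cheaply, in addition to the presence of buyers who value it.

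Finally, our schemes revise prices after departures, and the analysis depends on this. We do not settle the question of \citet{ceff} and \citet{eff} in its original form, which asks whether static prices can beat one half for submodular buyers.

\end{document}
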